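\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{vmargin}

\newcommand{\qed}{{\vrule height5pt width5pt depth1pt}}
\newcommand{\bB}{{\mathbb{B}}}
\newcommand{\bK}{{\mathbb{K}}}
\newcommand{\bM}{{\mathbb{M}}}
\newcommand{\A}{{\mathcal{A}}}
\newcommand{\B}{{\mathcal{B}}}
\newcommand{\C}{{\mathcal{C}}}
\newcommand{\D}{{\mathcal{D}}}
\newcommand{\E}{{\mathcal{E}}}
\newcommand{\F}{{\mathcal{F}}}
\newcommand{\M}{{\mathcal{M}}}
\newcommand{\N}{{\mathcal{N}}}
\newcommand{\Q}{{\mathcal{Q}}}
\newcommand{\T}{{\mathcal{T}}}
\newcommand{\U}{{\mathcal{U}}}
\renewcommand{\O}{{\mathcal{O}}}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{{\operatorname{id}}}
\newcommand{\dist}{{\operatorname{dist}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
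\newenvironment{rk}{\refstepcounter{thm}\noindent{\bf Remark \thethm\ }}{\smallskip}
\newenvironment{proof}[1][]{\noindent {\it Proof #1}: }{\hbox{~}\hfill\qed\smallskip}

\title{A noncommutative Amir-Cambern theorem for separable $C^*$-algebras and the weak expectation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every separable $C^*$-algebra is stable for the maximal Banach-Mazur distance, and that every separable $C^*$-algebra with the weak expectation property is stable for the Banach-Mazur cb-distance. The main step is a perturbation theorem for near inclusions which uses no amenability. It also yields a tensorial form of the Kadison-Kastler conjecture for separable $C^*$-algebras with the weak expectation property. Finally, we characterize this property by the behaviour of close $*$-homomorphisms.
\end{abstract}

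\section{Introduction}

The subject of this note is the stability of separable $C^*$-algebras under small perturbations of their linear structure. Amir and Cambern \cite{A,Ca} proved that two $C(K)$-spaces at Banach-Mazur distance less than $2$ are $*$-isomorphic. Ricard and Roydor \cite{RR} obtained a noncommutative version for the distance
$$d_{cb}(\A,\B)=\inf\big\{\|T\|_{cb}\|T^{-1}\|_{cb}\ :\ T:\A\to\B \mbox{ a linear isomorphism}\big\}.$$
They showed that a $C^*$-algebra close enough to a von Neumann algebra, or to a separable nuclear $C^*$-algebra, is $*$-isomorphic to it. The second case rests on the theorem of Christensen, Sinclair, Smith, White and Winter \cite{CSSWW}. The proof of that theorem averages over an approximate diagonal, so it stops at nuclear algebras. Our aim is to remove this restriction.

The maximal norm of a linear map $T:\A\to\B$ between $C^*$-algebras is
$$\|T\|_{mb}=\sup_{\D}\big\|T\otimes\id_\D:\A\otimes_{\max}\D\to\B\otimes_{\max}\D\big\|,$$
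where $\D$ runs over all unital $C^*$-algebras (see \cite{P4,PR}). Using it in place of the cb-norm defines the maximal Banach-Mazur distance $d_{mb}$. Recall also that $\B\subset\bB(H)$ has Lance's weak expectation property (WEP) if the inclusion $\B\to\B^{**}$ extends to a completely positive contraction on $\bB(H)$. Our main result is:

\smallskip

\noindent\textbf{Theorem A.} \textit{There is a universal constant $\eps_0>0$ such that two separable $C^*$-algebras $\A$ and $\B$ are $*$-isomorphic in each of the following cases:\\
(i) $d_{mb}(\A,\B)<1+\eps_0$;\\
(ii) $d_{cb}(\A,\B)<1+\eps_0$ and one of the two algebras has the WEP.}

\smallskip

Nothing besides separability is assumed in (i), and separability cannot be dropped (see Remark \ref{sep}). The class in (ii) is much larger than the nuclear one. Every separable $C^*$-algebra is contained in a separable one with the WEP, and the class also includes Pisier's non-nuclear algebra with the WEP and the local lifting property \cite{P3}.

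The same method applies to the problem of Kadison and Kastler \cite{KK}. For subalgebras $\A,\B$ of a $C^*$-algebra, let $d_{KK}(\A,\B)$ be the Hausdorff distance between their unit balls. They conjectured that close algebras on a Hilbert space are unitarily conjugate. This holds for separable nuclear $C^*$-algebras on a separable Hilbert space \cite{CSSWW}. Two recent preprints prove it for von Neumann algebras \cite{O1} and disprove it for general separable $C^*$-algebras \cite{O2}; we use neither. For $\A,\B\subset\bB(H)$, put
$$d_{\otimes}(\A,\B)=\sup_{\D}\ d_{KK}(\A\otimes_{\min}\D,\ \B\otimes_{\min}\D),$$
the distances being computed in $\bB(H)\otimes_{\min}\D$.

\smallskip

\noindent\textbf{Theorem B.} \textit{Let $\A$ and $\B$ be $C^*$-algebras on a separable Hilbert space $H$. If $\A$ is separable with the WEP and $d_\otimes(\A,\B)<10^{-5}$, then $\B=z\A z^*$ for a unitary $z\in\bB(H)$.}

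\smallskip

When $\A$ is nuclear, $d_\otimes$ is controlled by $d_{KK}$, so Theorem B contains the conjugacy theorem of \cite{CSSWW} (see Remark \ref{nuc}). For non-nuclear algebras, we make no claim under an assumption on $d_{KK}$ alone.

Both theorems follow from a result on near inclusions, Theorem \ref{main}, in which the smaller algebra is an arbitrary separable $C^*$-algebra. It should be compared with the theorem of Hirshberg, Kirchberg and White \cite{HKW}, where the smaller algebra is nuclear. The idea is to keep the commutant in all the estimates, which is what the maximal tensor product allows. Christensen's basic construction argument \cite{C1} then produces a unitary in the bidual that conjugates one algebra into the other. Approximating this unitary by convex combinations leaves an error which is completely positive and of second order. We can therefore iterate, in the spirit of \cite{J1}, and obtain unitaries close to $1$ that move any finite set almost into the larger algebra. An intertwining argument modelled on \cite{CSSWW} concludes.

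We finally show that, for perturbations of $*$-homomorphisms, the WEP is exactly the right hypothesis. Here $\O_2$ is the Cuntz algebra.

\smallskip

\noindent\textbf{Theorem C.} \textit{A unital $C^*$-algebra $\B$ has the WEP if and only if there is $\gamma>0$ such that any two unital $*$-homomorphisms $\phi,\psi$ from a separable unital $C^*$-algebra into $\B\otimes\O_2$ with $\|\phi-\psi\|_{cb}<\gamma$ are approximately unitarily equivalent. In that case one can take $\gamma=1/4$.}

\smallskip

The proof also shows that the WEP cannot be removed from Theorem A (ii), see Corollary \ref{ext}.

\section{Maximal near inclusions}

In this section we show that a near inclusion which survives maximal tensor products can be corrected on finite sets by unitaries close to $1$. We refer to \cite{BO,P2} for tensor products of $C^*$-algebras. The algebraic tensor product is denoted by $\odot$, the letter $\D$ always stands for a unital $C^*$-algebra, and $T_\D=T\otimes\id_\D$.

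We use the following standard facts on the maximal norm, all of which can be found in \cite{P2}.
\begin{itemize}
\item[(F1)] The mb-norm is submultiplicative and dominates the cb-norm. It equals the usual norm on completely positive maps, and $x\mapsto axb$ has mb-norm at most $\|a\|\|b\|$.
\item[(F2)] If $\B$ has the WEP, for instance if $\B=\bB(H)$, then $\|T\|_{mb}=\|T\|_{cb}$ for all $T:\A\to\B$.
\item[(F3)] (Kirchberg) If $\N\subset\bB(H)$ is a von Neumann algebra and $T:\A\to\N$ is linear, then $\|T\|_{mb}$ is the cb-norm of the map $a\otimes y\mapsto T(a)y$ from $\A\otimes_{\max}\N'$ to $\bB(H)$.
\end{itemize}

A subalgebra $\B\subset\C$ is \textit{relatively weakly injective} \cite{Ki} if there is a completely positive contraction $P:\C\to\B^{**}$ which fixes $\B$. This holds for every $\C$ when $\B$ has the WEP, and for every $\B$ when $\C=\B^{**}$. We identify $\B^{**}$ with the weak$^*$ closure of $\B$ in $\C^{**}$.

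\begin{defi}
Let $\A,\B$ be $C^*$-subalgebras of $\C$. We write $\A\subset_\gamma\B$ if $\dist(x,\B)\leq\gamma\|x\|$ for all $x\in\A$. We write $\A\subset^{\max}_\gamma\B$ if, for every $\D$ and every $z\in\A\odot\D$,
$$\inf_{z'\in\B\odot\D}\|z-z'\|_{\C\otimes_{\max}\D}\leq\gamma\,\|z\|_{\A\otimes_{\max}\D}.$$
\end{defi}

Our substitute for amenability is Christensen's theorem \cite{C3}: if $\pi$ is a unital $*$-representation on $H$ and $\delta$ is a completely bounded $\pi$-derivation into $\bB(H)$, then $\delta=[\pi(\cdot),t]$ with $\|t\|\leq\|\delta\|_{cb}$. The mb-norm keeps $t$ in the right algebra.

\begin{lemma}\label{der}
Let $\A$ be a unital $C^*$-algebra, $\N$ a von Neumann algebra and $\phi,\psi:\A\to\N$ unital $*$-homomorphisms.\\
(i) If $\delta:\A\to\N$ is a $\phi$-derivation with $\|\delta\|_{mb}\leq\gamma$, then $\delta=[\phi(\cdot),t]$ for some $t\in\N$ with $\|t\|\leq\gamma$.\\
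(ii) If $\|\phi-\psi\|_{mb}\leq\gamma<1$, then $\psi=w^*\phi(\cdot)w$ for a unitary $w\in\N$ with $\|w-1\|\leq2\gamma$.
\end{lemma}
\begin{proof}
The map $a\otimes y\mapsto\delta(a)y$ is a derivation on $\A\otimes_{\max}\N'$ for the representation $a\otimes y\mapsto\phi(a)y$. Its cb-norm is at most $\gamma$, so it is implemented by some $t$ with $\|t\|\leq\gamma$. It vanishes on $1\otimes\N'$, hence $t\in\N$. This proves (i).

For (ii), apply (i) in $\bM_2(\N)$ to the $(\phi\oplus\psi)$-derivation $x\mapsto e_{12}\otimes(\phi(x)-\psi(x))$. We get $t\in\N$ with $\|t\|\leq\gamma$ and $\phi(x)-\psi(x)=\phi(x)t-t\psi(x)$. Thus $s=1-t$ is invertible and $\phi(x)s=s\psi(x)$ for all $x$. Then $s^*s$ commutes with $\psi(\A)$, and $w=s|s|^{-1}$ works.
\end{proof}

For the rest of this section, we call $(\A,\B,\C)$ \textit{admissible} if $\C$ is a unital $C^*$-algebra, $\A$ and $\B$ are $C^*$-subalgebras containing its unit, $\A$ is separable and $\B$ is relatively weakly injective in $\C$. We first solve the problem in the bidual.

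\begin{prop}\label{bidual}
Let $(\A,\B,\C)$ be admissible with $\A\subset^{\max}_\gamma\B$ and $\gamma<1/8$. There is a unitary $w\in\C^{**}$ with $\|w-1\|\leq16\gamma$ such that $\theta(x)=w^*xw$ lies in $\B^{**}$ for all $x\in\A$. Moreover $\|\theta(x)-x\|\leq8\gamma\|x\|$, and $\theta(\A)\subset^{\max}_{7\gamma}\B$ inside $\B^{**}$.
\end{prop}
\begin{proof}
Let $P:\C\to\B^{**}$ be unital, completely positive and the identity on $\B$. Represent $\C^{**}$ as a von Neumann algebra on a Hilbert space, and write $P=W^*\sigma(\cdot)W$ by Stinespring's theorem. Put $e=WW^*$ and $\N=(\sigma(\C)\cup\{e\})''$. Since $P$ is multiplicative on $\B$, the projection $e$ commutes with $\sigma(\B)$. Since
$$W^*\sigma(c_1)e\sigma(c_2)e\cdots e\sigma(c_n)W=P(c_1)P(c_2)\cdots P(c_n),$$
we have $W^*\N W\subset\B^{**}$.

The map $[\sigma(\cdot),e]:\C\to\N$ has mb-norm at most $1$, because $e$ is a projection. It vanishes on $\B$. By the hypothesis, its restriction to $\A$ has mb-norm at most $\gamma$. Lemma \ref{der} gives $t\in\N$ with $\|t\|\leq\gamma$ such that $e-t$ commutes with $\sigma(\A)$, and we may take $t$ selfadjoint. The spectral projection $e'=\chi_{[1/2,\infty)}(e-t)$ commutes with $\sigma(\A)$, and $\|e'-e\|\leq2\gamma$. Hence $e'=vev^*$ for a unitary $v\in\N$ with $\|v-1\|\leq\sqrt2\,\|e'-e\|\leq3\gamma$.

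The isometry $vW$ has range projection $e'$, so $\theta(x)=W^*v^*\sigma(x)vW$ defines a unital $*$-homomorphism $\theta:\A\to\B^{**}$. By (F1),
\begin{equation}\label{thetaP}
\|\theta-P_{|\A}:\A\to\B^{**}\|_{mb}\leq6\gamma .
\end{equation}
The map $x\mapsto P(x)-x$ from $\C$ to $\C^{**}$ has mb-norm at most $2$ and vanishes on $\B$. So its restriction to $\A$ has mb-norm at most $2\gamma$. Therefore $\theta$ is within $8\gamma$ of the inclusion $\A\to\C^{**}$ for the mb-norm, and Lemma \ref{der} provides $w$.

Finally, for $z\in\A\odot\D$ and $z'\in\B\odot\D$,
$$\theta_\D(z)-z'=(\theta-P)_\D(z)+P_\D(z-z')$$
in $\B^{**}\otimes_{\max}\D$. Together with \eqref{thetaP}, this gives the last assertion.
\end{proof}

We fix a free ultrafilter $\U$ on $\mathbb N$, and denote by $\C^\U$ the norm ultrapower of $\C$. The next Lemma is well known; we include the argument.

\begin{lemma}\label{ultra}
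If $\B$ is relatively weakly injective in $\C$, then so is $\B^\U$ in $\C^\U$.
\end{lemma}
\begin{proof}
By the principle of local reflexivity, every finite dimensional $X\subset\C$ admits maps $X\to\B$ that fix $X\cap\B$ and have norm arbitrarily close to $1$. Let $X\subset\C^\U$ be finite dimensional. Lift a basis of $X$ which extends a basis of $X\cap\B^\U$, the latter being lifted to sequences in $\B$. Applying the above in each coordinate gives a contraction $X\to\B^\U$ that fixes $X\cap\B^\U$.

A weak$^*$ cluster point of these maps is a contraction $\C^\U\to(\B^\U)^{**}$ fixing $\B^\U$. Its normal extension is a norm one projection from $(\C^\U)^{**}$ onto $(\B^\U)^{**}$. It is completely positive by Tomiyama's theorem.
\end{proof}

The following Lemma is the key point. It brings $w$ back from the bidual with an error which is quadratic in $\gamma$, and which is again controlled in the maximal sense.

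\begin{lemma}\label{newton}
Let $(\A,\B,\C)$ be admissible with $\A\subset_\gamma^{\max}\B$ and $\gamma\leq1/2000$. There is a unitary $u\in\C^\U$ such that $\|u-1\|\leq32\gamma$ and $u^*\A u\subset^{\max}_{\gamma/2}\B^\U$ inside $\C^\U$.
\end{lemma}
\begin{proof}
Let $w$ be given by Proposition \ref{bidual} and put $\beta=16\gamma$. By Kaplansky's theorem applied to $-i\log w$, the unitary $w$ is a strong$^*$ limit of unitaries $c\in\C$ with $\|c-1\|\leq\beta$. Consider the convex set of maps
\begin{equation}\label{conv}
\phi(x)=\sum_j\lambda_jc_j^*xc_j ,
\end{equation}
where the $c_j$ are such unitaries and $(\lambda_j)$ is a finite probability vector. For $x_1,\dots,x_n\in\A$, the weak$^*$ closure of the convex set of tuples $(\phi(x_i))_i$ contains $(w^*x_iw)_i\in(\B^{**})^n$. By the Hahn-Banach theorem, this convex set is at distance $0$ from $\B^n$. As $\A$ is separable, there is a sequence $(\phi_n)$ of maps of the form \eqref{conv} with $\dist(\phi_n(x),\B)\to0$ for all $x\in\A$. It defines a map $\Phi:\A\to\B^\U$.

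For $\phi$ as in \eqref{conv}, put $m=\sum_j\lambda_jc_j$. Then $\|m-1\|\leq\beta$, and
$$\phi(x)-m^*xm=\sum_j\lambda_j(c_j-m)^*x(c_j-m)$$
is completely positive. Its value at $1$ is
$$1-m^*m=\sum_j\lambda_j(c_j-m)^*(c_j-m)\leq\sum_j\lambda_j(c_j-1)^*(c_j-1)\leq\beta^2 .$$
Passing to the ultrapower, we obtain a contraction $m\in\C^\U$ with $\|m-1\|\leq\beta$ such that $\Phi-m^*(\cdot)m:\A\to\C^\U$ is completely positive of norm $\|1-m^*m\|\leq\beta^2$. The unitary $u=m|m|^{-1}$ satisfies $\|u-m\|\leq\beta^2$, so $\|u-1\|\leq2\beta$. By (F1),
$$\|\Phi-u^*(\cdot)u:\A\to\C^\U\|_{mb}\leq3\beta^2=768\gamma^2\leq\gamma/2 .$$
Since $\Phi$ takes its values in $\B^\U$, the proof is complete.
\end{proof}

We can now state the main result of this section.

\begin{thm}\label{exist}
Let $(\A,\B,\C)$ be admissible with $\A\subset_\gamma^{\max}\B$ and $0<\gamma\leq1/2000$. For every finite set $F\subset\A$ and every $\eps>0$, there is a unitary $u\in\C$ such that
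$$\|u-1\|<65\gamma\qquad\mbox{and}\qquad\dist(u^*xu,\B)<\eps\quad(x\in F).$$
\end{thm}
\begin{proof}
By Lemma \ref{ultra}, the triple $(u^*\A u,\B^\U,\C^\U)$ of Lemma \ref{newton} is admissible, so that Lemma can be iterated. Let $\B_r\subset\C_r$ be the $r$-fold iterated ultrapowers. After $r$ steps, we have a unitary $u\in\C_r$ with $\|u-1\|\leq64\gamma$ and $u^*\A u\subset_{2^{-r}\gamma}\B_r$. For $r$ large, the two required strict inequalities hold for the pair $(\B_r,\C_r)$.

A unitary in an ultrapower lifts to a sequence of unitaries, and finitely many strict norm inequalities hold at some coordinate. So the inequalities pass from $(\B_r,\C_r)$ to $(\B_{r-1},\C_{r-1})$, and eventually to $(\B,\C)$.
\end{proof}

\section{A noncommutative Amir-Cambern Theorem}

\subsection{From near inclusions to embeddings}

To compare two unitaries given by Theorem \ref{exist}, we need a form of Kaplansky's theorem with linear constraints.

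\begin{lemma}\label{kap}
For every $\eps>0$ there is $\delta(\eps)>0$ with the following property. Let $\B$ be a unital $C^*$-algebra and $u\in\B^{**}$ a unitary with $\|u-1\|<\kappa\leq1/2$. Let $(p_i),(q_i)$ be finite families in $\B$, of norm at most $3$, with $\|u^*p_iu-q_i\|<\delta(\eps)$. Then $u$ is a strong$^*$ limit of unitaries $b\in\B$ such that $\|b-1\|<2\kappa$ and $\|b^*p_ib-q_i\|<\eps$ for all $i$.
\end{lemma}
\begin{proof}
Write $\delta=\delta(\eps)$, and let $S$ be the convex set of all $s\in\B$ with
$$\|s-1\|<\kappa,\qquad\|p_is-sq_i\|<\delta,\qquad\|p_i^*s-sq_i^*\|<\delta .$$
These are strict bounds on finitely many affine functions of $s$, and $u$ satisfies them in $\B^{**}$. By the theorems of Goldstine and Mazur, $u$ is in the weak$^*$ closure of $S$. By convexity, it is in the strong$^*$ closure.

For $s\in S$, the spectrum of $s^*s$ lies in $[1/4,9/4]$ and $\|[s^*s,q_i]\|\leq3\delta$. Approximating $t^{-1/2}$ by polynomials on this interval shows that $\|[\,|s|^{-1},q_i]\|$ tends to $0$ with $\delta$, uniformly in all the data. The unitary $b=s|s|^{-1}$ satisfies $\|b-1\|<2\kappa$ and
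$$p_ib-bq_i=(p_is-sq_i)|s|^{-1}+s\,[q_i,|s|^{-1}],$$
which has norm less than $\eps$ if $\delta$ is small enough. When $s\to u$ in the strong$^*$ topology, so does $b$.
\end{proof}

\begin{thm}\label{main}
Let $\A,\B$ be $C^*$-subalgebras of a $C^*$-algebra $\C$, with $\A$ separable and $\B$ relatively weakly injective in $\C$. Assume that $\A\subset_\gamma^{\max}\B$ with $0<\gamma\leq10^{-5}$. Let $F$ be a finite subset of the unit ball of $\A$, and $\pi$ a representation of $\C$ on a separable Hilbert space $H$. Then there are an injective $*$-homomorphism $\alpha:\A\to\B$ and a unitary $z\in\pi(\C)''$ such that
$$\|\alpha(x)-x\|\leq2000\gamma\quad(x\in F),\qquad\pi(\alpha(x))=z^*\pi(x)z\quad(x\in\A).$$
If moreover $\B$ is separable and $\B\subset_{1/4}\A$, then $\alpha$ can be chosen onto.
\end{thm}
\begin{proof}
We give the proof under the additional hypotheses. Without them, one simply omits everything that concerns the elements $b_n$ and $a_n$ below.

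The first step is a reduction. Adjoin a new unit to $\C$, and the same unit to $\A$ and $\B$. The resulting triple $(\A^+,\B^+,\C^+)$ is admissible, and the two near inclusion constants are at most doubled. Proposition \ref{bidual} gives $w$ and $\theta:\A^+\to\N=(\B^+)^{**}$ with $\|\theta(x)-x\|\leq16\gamma\|x\|$. Put $\A_0=\theta(\A^+)$ and $g=14\gamma$. Then $(\A_0,\B^+,\N)$ is admissible, and
$$\A_0\subset_g^{\max}\B^+,\qquad\B^+\subset_{0.51}\A_0 .$$
We still write $\pi$ for its unital normal extension to $(\C^+)^{**}$, which contains $\N$.

The second step is the intertwining. Let $\eps_n=2^{-n}\gamma$. Choose a decreasing sequence $\delta_n>0$ with $2\delta_n\leq\min\{\delta(\eps_n/2),\eps_n/2\}$. Let $(x_n)$, $(b_n)$ and $(\xi_n)$ be dense sequences in the unit balls of $\A_0$, $\B^+$ and $H$. We construct increasing finite sets $F_n\subset\A_0$ of elements of norm at most $2$, with $F_n\supset\theta(F)\cup\{x_1,\dots,x_n\}$, and unitaries $u_n\in\N$, $y_n\in\B^+$. With $z_n=u_ny_n$, they will satisfy:
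\begin{itemize}
\item[(a)] $\|u_n-1\|<65g$ and $\dist(u_n^*xu_n,\B^+)<\delta_n$ for $x\in F_n$;
\item[(b)] $\|z_{n+1}^*xz_{n+1}-z_n^*xz_n\|\leq\eps_n$ for $x\in F_n$;
\item[(c)] $\|\pi(z_{n+1}-z_n)\xi_j\|+\|\pi(z_{n+1}-z_n)^*\xi_j\|\leq2^{-n}$ for $j\leq n$;
\item[(d)] $\|z_{n+1}^*a_nz_{n+1}-b_n\|\leq2/3$ for some $a_n\in F_{n+1}$.
\end{itemize}
Start with $F_1=\theta(F)\cup\{x_1\}$, $y_1=1$, and $u_1$ given by Theorem \ref{exist}. Suppose that $F_n,u_n,y_n$ are known. Pick $a_n\in\A_0$ with $\|a_n-y_nb_ny_n^*\|\leq0.52$, and set $F_{n+1}=F_n\cup\{a_n,x_{n+1}\}$. Theorem \ref{exist} gives $u_{n+1}$ satisfying (a).

For $x\in F_n$, choose $p_x,q_x\in\B^+$ at distance less than $\delta_n$ from $u_{n+1}^*xu_{n+1}$ and $u_n^*xu_n$ respectively. The unitary $u=u_{n+1}^*u_n\in\N$ satisfies $\|u-1\|<130g$ and $\|u^*p_xu-q_x\|<2\delta_n$. By Lemma \ref{kap}, there are unitaries $b\in\B^+$ with $\|b-1\|<260g$ and
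$$\|(u_{n+1}b)^*x(u_{n+1}b)-u_n^*xu_n\|\leq\eps_n\qquad(x\in F_n),$$
such that $u_{n+1}b$ is arbitrarily close to $u_n$ in the strong$^*$ topology. Put $y_{n+1}=by_n$. Then (b) holds, and so does (c) for a suitable $b$. Finally $\|z_{n+1}-y_n\|\leq325g$, so
$$\|z_{n+1}^*a_nz_{n+1}-b_n\|\leq0.52+650g\leq2/3,$$
which is (d).

We now pass to the limit. By (b), $\alpha_0(x)=\lim_nz_n^*xz_n$ exists in norm for all $x\in\A_0$, and $\alpha_0$ is an isometric unital $*$-homomorphism. By (a), it takes its values in $\B^+$. By (b) and (d), every element of the unit ball of $\B^+$ is at distance at most $2/3+\gamma<1$ from the closed subspace $\alpha_0(\A_0)$. Hence $\alpha_0$ is onto, by the Riesz lemma.

Let $\alpha=\alpha_0\theta$. For $x\in\A$, the element $\alpha(x)$ is a norm limit of unitary conjugates of $x$ in $(\C^+)^{**}$. It therefore lies in $\C^{**}\cap\B^+=\B$, and so $\alpha(\A)=\B$. For $x\in F$,
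$$\|\alpha(x)-x\|\leq16\gamma+130g+\sum_n\eps_n\leq2000\gamma .$$
By (c), $\pi(z_n)$ converges in the strong$^*$ topology to a unitary $z_0$, and we take $z=\pi(w)z_0$.
\end{proof}

\subsection{Proofs of Theorems A and B}

Theorem B only requires us to pass from minimal to maximal tensor products.

\smallskip

\begin{proof}[of Theorem B]
Let $\gamma=10^{-5}$. Since $\A$ is separable and $d_{KK}(\A,\B)<\gamma$, the Riesz lemma shows that $\B$ is separable. We claim that $\B\subset^{\max}_\gamma\A$ inside $\bB(H)$.

Write $\D$ as a quotient of the full $C^*$-algebra $\D_0$ of a free group. An element $x\in\B\odot\D$ of maximal norm less than $1$ lifts to the unit ball of $\B\otimes_{\max}\D_0$. The image of this lift in $\bB(H)\otimes_{\min}\D_0$ is within $\gamma$ of $\A\odot\D_0$. By Kirchberg's theorem \cite{P2}, $\bB(H)\otimes_{\min}\D_0=\bB(H)\otimes_{\max}\D_0$. Applying the quotient map onto $\bB(H)\otimes_{\max}\D$ proves the claim.

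As $\A$ has the WEP, Theorem \ref{main} applies with the roles of $\A$ and $\B$ exchanged, $\C=\bB(H)$ and $\pi=\id$. It gives $z^*\B z=\A$.
\end{proof}

For Theorem A, we need the von Neumann algebra case of \cite{RR} in the following form (see the proof of Theorem B and Remark 3.6 there).

\begin{thm}\label{RRthm}
For every $\eta>0$, there is $\delta>0$ with the following property. If $\Lambda:\M\to\N$ is a linear isomorphism between von Neumann algebras with $\|\Lambda\|_{cb}\leq1$ and $\|\Lambda^{-1}\|_{cb}\leq1+\delta$, then $\|\Lambda-\pi(\cdot)v\|_{cb}\leq\eta$ for some $*$-isomorphism $\pi:\M\to\N$ and some unitary $v\in\N$.
\end{thm}

\begin{proof}[of Theorem A]
Let $\eta=10^{-7}$ and let $\eps_0\leq\eta$ be given by Theorem \ref{RRthm}. Take a linear isomorphism $L:\A\to\B$ of norm at most $1$ whose inverse has norm at most $1+\eps_0$. These are mb-norms in case (i). They are cb-norms in case (ii), where we may assume that $\B$ has the WEP. Represent $\N=\B^{**}$ as a von Neumann algebra on a Hilbert space $H$.

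We first find a unital $C^*$-algebra $\C$ in which $\B$ is relatively weakly injective, a $*$-homomorphism $\theta:\A\to\C$ and a contraction $l\in\C$ such that
\begin{equation}\label{Ltheta}
\|L-\theta(\cdot)l:\A\to\C\|_{mb}\leq10\eta,\qquad\|ll^*-1\|\leq2\eta .
\end{equation}
In case (ii), take $\C=\bB(H)$, apply Theorem \ref{RRthm} to $L^{**}$ and use (F2).

In case (i), take $\C=\N$ and $l=L^{**}(1)$. The point is to apply Theorem \ref{RRthm} with the commutant attached, that is, to
$$\Lambda=(L_{\N'})^{**}:(\A\otimes_{\max}\N')^{**}\to(\B\otimes_{\max}\N')^{**}.$$
This gives $\pi$ and $v$. Let $r$ be the normal representation of $(\B\otimes_{\max}\N')^{**}$ on $H$ with $r(b\otimes y)=by$, and put $\rho=r\pi$. Then $\|r\Lambda-\rho(\cdot)r(v)\|_{cb}\leq\eta$. For $a\in\A$ and $y\in\N'$, we have $r\Lambda(a\otimes y)=L(a)y$ and $r\Lambda(1\otimes y)=ly=yl$.

Taking $y=1$ gives $\|l-r(v)\|\leq\eta$, hence the second inequality in \eqref{Ltheta}. It also follows that $y\mapsto\rho(1\otimes y)$ is within $2\eta$ of the inclusion $\N'\to\bB(H)$ in cb-norm. By (F2) and Lemma \ref{der}, there is a unitary $w\in\bB(H)$ with $\|w-1\|\leq4\eta$ and $w^*\rho(1\otimes y)w=y$ for all $y\in\N'$. So $\theta(a)=w^*\rho(a\otimes1)w$ commutes with $\N'$, and $\theta$ maps $\A$ into $\N$. Now
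$$\big(L(a)-\theta(a)l\big)y=\big(L(a)y-\rho(a\otimes y)r(v)\big)+\rho(a\otimes y)\big(r(v)-l\big)+\big(\rho(a\otimes y)-w^*\rho(a\otimes y)w\big)l .$$
As maps on $\A\otimes_{\max}\N'$, the three terms on the right have cb-norms at most $\eta$, $\eta$ and $8\eta$. Thus \eqref{Ltheta} follows from (F3).

We finish both cases together. As $L$ is bounded below, \eqref{Ltheta} shows that $\theta$ is injective. By (F2), $\|L\|_{mb}\leq1$ in case (ii) as well. So for $z\in\A\odot\D$ and $a\in\A$, \eqref{Ltheta} gives
\begin{equation}\label{prod}
\big\|L_\D(z)(L(a)^*\otimes1)-\theta_\D\big(z(a^*\otimes1)\big)\big\|_{\C\otimes_{\max}\D}\leq22\eta\,\|z\|_{\max}\|a\| .
\end{equation}
The first term belongs to $\B\odot\D$. Letting $a$ run through an approximate unit, we get $\theta(\A)\subset^{\max}_{22\eta}\B$. Conversely, every $b$ in the unit ball of $\B$ is a product of two contractions. Hence $b=L(x)L(a)^*$ with $\|x\|,\|a\|\leq1+\eps_0$, and \eqref{prod} yields $\B\subset_{1/4}\theta(\A)$. Theorem \ref{main} shows that $\theta(\A)$ and $\B$ are $*$-isomorphic.
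\end{proof}

\begin{rk}\label{nuc}
Let $\A$ be nuclear, let $d_{KK}(\A,\B)$ be small, and let $\C$ be generated by $\A$, $\B$ and an adjoined unit. Then $\A^{**}$ is injective. By \cite[Theorem 4.3]{C2}, there is a unitary $w\in\C^{**}$ with $w^*\A^{**}w=\B^{**}$ and $\|w-1\|=O(d_{KK}(\A,\B))$. The maps \eqref{conv} built from $w$ and from $w^*$ are within $2\|w-1\|$ of the identity in cb-norm, so $d_\otimes(\A,\B)=O(d_{KK}(\A,\B))$. Theorem B thus recovers the conjugacy theorem of \cite{CSSWW}. Even in this case, the unitary $z$ cannot always be chosen close to $1$ \cite{J2}.
\end{rk}

\begin{rk}\label{sep}
By (F2), $d_{mb}$ and $d_{cb}$ agree on nuclear algebras. The nonseparable nuclear examples of \cite{CC}, recalled in \cite{RR}, therefore show that both parts of Theorem A need separability.
\end{rk}

\subsection{Necessity of the weak expectation property}

To prove Theorem C, we show that a failure of the WEP produces a small but nontrivial deformation of a semicircular system. The construction is an operator valued relative of the deformation of Pytlik and Szwarc \cite{PS}. The use of row and column decompositions to detect injectivity goes back to \cite{HP}.

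For a tuple $y=(y_1,\dots,y_k)$ in a $C^*$-algebra, put
$$\|y\|_R=\Big\|\sum y_iy_i^*\Big\|^{1/2},\qquad\|y\|_C=\Big\|\sum y_i^*y_i\Big\|^{1/2},\qquad\|y\|_{oh}=\Big\|\sum y_i\otimes\overline{y_i}\Big\|_{\min}^{1/2}.$$
Let $\|y\|_{R+C}$ be the infimum of $\|r\|_R+\|c\|_C$ over all decompositions $y=r+c$ inside the given algebra. We use two known results. By a theorem of Pisier \cite{P1}, on tuples in $\bB(H)$, $\|\cdot\|_{oh}$ is the complex interpolation norm of parameter $1/2$ between $\|\cdot\|_R$ and $\|\cdot\|_C$. By a theorem of Haagerup \cite[Chapter 23]{P2}, $\B$ has the WEP if and only if the minimal and maximal norms of $\sum y_i\otimes\overline{y_i}$ agree for all tuples $y$ in $\B$.

\begin{lemma}\label{gap}
If $\B$ fails the WEP, then for every $\eps>0$ there is a tuple $y$ of selfadjoint elements in some $\bM_m(\B)$ with $\|y\|_{oh}\leq\eps$ and $\|y\|_{R+C}>2$.
\end{lemma}
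\begin{proof}
Replacing $y_i$ by $e_{12}\otimes y_i+e_{21}\otimes y_i^*$ at most doubles $\|y\|_{oh}$ and does not decrease $\|y\|_{R+C}$. So we can ignore selfadjointness. Suppose, for a contradiction, that $\|y\|_{R+C}<K\|y\|_{oh}$ for all nonzero tuples in all $\bM_m(\B)$.

Let $y\in\B^k$ with $\|y\|_{oh}=1$, let $j\geq0$ and $m=16^j$. The tuple $(e_{1l}\otimes y_i)_{i\leq k,\,l\leq m}$ has $oh$-norm $m^{1/4}=2^j$. So $e_{1l}\otimes y_i=r_{il}+c_{il}$, where $\|(r_{il})\|_R$ and $\|(c_{il})\|_C$ are at most $K2^j$. Let $r^j_i$ be the average over $l$ of the $(1,l)$ entry of $r_{il}$, and define $c_i^j$ in the same way. By convexity,
$$r_i^jr_i^{j*}\leq\frac1m\sum_l(r_{il}r_{il}^*)_{11},\qquad c_i^{j*}c_i^j\leq\frac1m\sum_l(c_{il}^*c_{il})_{ll}.$$
Therefore
$$y=r^j+c^j,\qquad\|r^j\|_R\leq K2^{-j},\qquad\|c^j\|_C\leq K2^j .$$
Using the $e_{l1}$ instead, we get the same statement for $j<0$.

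Let $J$ be the least positive integer with $4^J\geq\sqrt k$, and write
$$y=r^J+\sum_{j=-J}^{J-1}(r^j-r^{j+1})+c^{-J}.$$
We have $r^j-r^{j+1}=c^{j+1}-c^j$, and the row and column norms of a $k$-tuple differ by a factor at most $\sqrt k$. So each of these $2J+2$ tuples $d$ satisfies $\|d\|_R\|d\|_C\leq5K^2$. For any two of them,
$$\Big\|\sum_id_i\otimes\overline{d_i'}\Big\|_{\max}\leq\min\big\{\|d\|_R\|d'\|_C,\ \|d\|_C\|d'\|_R\big\}\leq5K^2 .$$
Thus $t=\sum y_i\otimes\overline{y_i}$ satisfies $\|t\|_{\max}\leq K'(\log2k)^2\|t\|_{\min}$ for every $y\in\B^k$, with $K'$ depending only on $K$. The element $(t^*t)^n$ has the same form, with $k^{2n}$ terms. Applying the inequality to it and taking $2n$-th roots gives $\|t\|_{\max}=\|t\|_{\min}$. By Haagerup's theorem, $\B$ has the WEP, a contradiction.
\end{proof}

Let $\F$ be the full Fock space, with orthonormal basis $(e_a)$ indexed by the words $a$ in the letters $1,2,\dots$ Let $p$ be the projection onto the vacuum vector $e_\emptyset$, and define
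$$\ell_je_a=e_{ja},\qquad R_ve_a=e_{av},\qquad s_j=\ell_j+\ell_j^* .$$
The $C^*$-algebra $\T$ generated by $p$ and the $\ell_j$ is separable and nuclear. The vacuum state $\omega$ is a faithful trace on $\Q=C^*(1,s_1,s_2,\dots)$.

\begin{lemma}\label{deform}
Let $y_1,\dots,y_k$ be selfadjoint elements of a unital $C^*$-algebra $\B$ with $\|y\|_{oh}\leq\eps<1$, and put $y_j=0$ for $j>k$. There is a unital $*$-homomorphism $\sigma_y:\Q\to\B\otimes\T$ such that
$$\sigma_y(s_j)=1\otimes s_j+y_j\otimes p,\qquad\|\sigma_y-\sigma_0\|_{cb}\leq\frac{2\eps}{1-\eps},$$
where $\sigma_0(x)=1\otimes x$.
\end{lemma}
\begin{proof}
Let $x$ be a polynomial in noncommuting selfadjoint variables $X_j$. With selfadjoint indeterminates $Y_j$, expand
$$x\big((1\otimes s_j+Y_j\otimes p)_j\big)=\sum_bY_b\otimes\Delta_b(x),$$
where $b$ runs over words, $Y_b$ is the corresponding monomial, and $\Delta_\emptyset(x)=x(s)$. Clearly $\Delta_b(x)^*=\Delta_{b^*}(x^*)$, where $b^*$ is the reversed word. Also $\Delta_b(X_jx)$ equals $s_j\Delta_b(x)+p\Delta_{b'}(x)$ if $b=jb'$, and $s_j\Delta_b(x)$ otherwise.

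We claim that, for every word $v$ and letter $i$,
\begin{equation}\label{Delta}
\Delta_{vi}(x)=R_v^*\,[R_i^*,x(s)].
\end{equation}
Both sides vanish for $x=1$. The commutator $[R_v^*,s_j]$ equals $pR_{v'}^*$ if $v=jv'$ and $0$ otherwise, and $R_v^*p=0$ unless $v$ is empty. So the right hand side of \eqref{Delta} satisfies the same recursion as the left hand side, and the claim follows by induction on the degree.

Fix $n\geq1$, and let $a=(a_b)$ be a tuple of operators indexed by the words of length $n$ in $1,\dots,k$. The isometries $R_v$ with $v$ of a given length have orthogonal ranges. Hence the columns $(R_v^*R_i^*x(s))_{v,i}$ and $(R_v^*x(s)R_i^*)_{v,i}$ have norm at most $\|x(s)\|$. By \eqref{Delta},
$$\Big\|\sum_{|b|=n}a_b\otimes\Delta_b(x)\Big\|\leq2\|a\|_R\,\|x(s)\| .$$
The same estimate holds when $x$ has matrix coefficients. Taking adjoints, it also holds with $\|a\|_C$, and then with $\|a\|_{oh}$ by interpolation.

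For $a_b=y_b$ we have $\sum_by_b\otimes\overline{y_b}=(\sum_iy_i\otimes\overline{y_i})^n$, so $\|a\|_{oh}\leq\eps^n$. Summing over $n\geq1$ shows that $\sigma_y$ is well defined on polynomials in the $s_j$ and satisfies the stated estimate. It then extends to $\Q$ by continuity.
\end{proof}

\begin{proof}[of Theorem C]
If $\B$ has the WEP, so does $\B\otimes\O_2$. If $\|\phi-\psi\|_{cb}<1/4$, then (F2) and Lemma \ref{der} give a unitary $w\in(\B\otimes\O_2)^{**}$ with $\|w-1\|<1/2$ and $w^*\phi(\cdot)w=\psi$. By Lemma \ref{kap}, $\phi$ and $\psi$ are approximately unitarily equivalent.

Suppose now that $\B$ fails the WEP, and let $0<\eps<1$. Take $y$ in $\bM_m(\B)$ as in Lemma \ref{gap}. By Kirchberg's embedding theorem \cite{KP}, $\bM_m\otimes\T$ embeds unitally in $\O_2$. So Lemma \ref{deform} gives unital $*$-homomorphisms $\sigma_0,\sigma_y:\Q\to\B\otimes\O_2$ at cb-distance at most $2\eps/(1-\eps)$. Extending $\id\otimes\omega:\bM_m\otimes\T\to\bM_m$ to $\O_2$ by Arveson's theorem, we obtain a unital completely positive map $\Psi:\B\otimes\O_2\to\bM_m(\B)$ with $\Psi(\sigma_y(s_i))=y_i$.

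For every unitary $u\in\B\otimes\O_2$,
$$\Psi\big(u^*\sigma_0(s_i)u\big)=\Psi\big(u^*(1\otimes\ell_i)u\big)+\Psi\big(u^*(1\otimes\ell_i^*)u\big).$$
As $\sum_i\ell_i\ell_i^*\leq1$, the first tuple on the right has row norm at most $1$ and the second has column norm at most $1$. If $\sigma_0$ and $\sigma_y$ were approximately unitarily equivalent, we would get $\|y\|_{R+C}\leq2$, contrary to the choice of $y$.
\end{proof}

We end with the consequence announced in the introduction. We write $\bK$ for the compact operators.

\begin{cor}\label{ext}
Let $\B$ be a separable unital $C^*$-algebra without the WEP. There is an extension $\E_0$ of $\Q$ by $\B\otimes\bK$ such that, for every $\eps>0$, some separable $C^*$-algebra $\E$ which is not $*$-isomorphic to $\E_0$ satisfies $d_{cb}(\E_0,\E)<1+\eps$.
\end{cor}
\begin{proof}
Take $y$ in $\bM_m(\B)$ as in Lemma \ref{gap}, with $\|y\|_{oh}$ small. Let $\bK$ act on $K=\mathbb C^m\otimes\F\otimes\ell_2$. Denote by $\tilde\sigma_0,\tilde\sigma_y:\Q\to M(\B\otimes\bK)$ the infinite repeats of $\sigma_0$ and $\sigma_y$, and put
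$$\E_0=\tilde\sigma_0(\Q)+\B\otimes\bK,\qquad\E=\tilde\sigma_y(\Q)+\B\otimes\bK .$$
Here $\tilde\sigma_0=1\otimes\lambda$, where $\lambda:\Q\to\bB(K)$ is an infinite multiple of the Fock representation. So $\E_0$ does not depend on $y$ or $m$, up to isomorphism. Both algebras are extensions of $\Q$ by $\B\otimes\bK$. The bijection $\tilde\sigma_0(x)+h\mapsto\tilde\sigma_y(x)+h$ is within $\|\sigma_y-\sigma_0\|_{cb}$ of the inclusion of $\E_0$ in $M(\B\otimes\bK)$, in cb-norm. Hence $d_{cb}(\E_0,\E)$ is as close to $1$ as we wish.

Suppose that $\beta:\E_0\to\E$ is a $*$-isomorphism. In both algebras, $\B\otimes\bK$ is the set of all $x$ such that $\tau(x^*x)=0$ for every tracial state $\tau$. So $\beta$ preserves this ideal, extends to $M(\B\otimes\bK)$, and induces an automorphism $\bar\beta$ of $\Q$. Extend $\lambda\bar\beta^{-1}$ to a unital completely positive map $\Phi:\T\to\bB(K)$. Then, modulo $\B\otimes\bK$,
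$$\tilde\sigma_y(s_i)=\beta\big(1\otimes\Phi(\ell_i)\big)+\beta\big(1\otimes\Phi(\ell_i^*)\big).$$
Compress this identity to $\mathbb C^m\otimes e_\emptyset\otimes f_n$, where $(f_n)$ is the basis of $\ell_2$, and let $n\to\infty$. We obtain $\|y\|_{R+C}\leq2$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} D. Amir, On isomorphisms of continuous function spaces, Israel J. Math. 3 (1965).

\bibitem{BO} N. P. Brown and N. Ozawa, \textit{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem{Ca} M. Cambern, On isomorphisms with small bound, Proc. Amer. Math. Soc. 18 (1967).

\bibitem{CC} M.-D. Choi and E. Christensen, Completely order isomorphic and close $C^*$-algebras need not be $*$-isomorphic, Bull. London Math. Soc. 15 (1983).

\bibitem{C1} E. Christensen, Perturbations of operator algebras II, Indiana Univ. Math. J. 26 (1977).

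\bibitem{C2} E. Christensen, Near inclusions of $C^*$-algebras, Acta Math. 144 (1980).

\bibitem{C3} E. Christensen, Extensions of derivations II, Math. Scand. 50 (1982).

\bibitem{CSSWW} E. Christensen, A. M. Sinclair, R. R. Smith, S. A. White and W. Winter, Perturbations of nuclear $C^*$-algebras, Acta Math. 208 (2012).

\bibitem{HP} U. Haagerup and G. Pisier, Bounded linear operators between $C^*$-algebras, Duke Math. J. 71 (1993).

\bibitem{HKW} I. Hirshberg, E. Kirchberg and S. White, Decomposable approximations of nuclear $C^*$-algebras, Adv. Math. 230 (2012).

\bibitem{J1} B. E. Johnson, Perturbations of Banach algebras, Proc. London Math. Soc. 34 (1977).

\bibitem{J2} B. E. Johnson, A counterexample in the perturbation theory of $C^*$-algebras, Canad. Math. Bull. 25 (1982).

\bibitem{KK} R. V. Kadison and D. Kastler, Perturbations of von Neumann algebras I. Stability of type, Amer. J. Math. 94 (1972).

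\bibitem{Ki} E. Kirchberg, On non-semisplit extensions, tensor products and exactness of group $C^*$-algebras, Invent. Math. 112 (1993).

\bibitem{KP} E. Kirchberg and N. C. Phillips, Embedding of exact $C^*$-algebras in the Cuntz algebra $\O_2$, J. Reine Angew. Math. 525 (2000).

\bibitem{O1} OpenAI, Universal strong Kadison-Kastler stability, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{O2} OpenAI, Close separable $C^*$-algebras without spatial conjugacy, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{P1} G. Pisier, The operator Hilbert space $OH$, complex interpolation and tensor norms, Mem. Amer. Math. Soc. 122 (1996).

\bibitem{P2} G. Pisier, \textit{Tensor products of $C^*$-algebras and operator spaces}, Cambridge University Press, 2020.

\bibitem{P3} G. Pisier, A non-nuclear $C^*$-algebra with the weak expectation property and the local lifting property, Invent. Math. 222 (2020).

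\bibitem{P4} G. Pisier, On the lifting property for $C^*$-algebras, J. Noncommut. Geom. 16 (2022).

\bibitem{PR} G. Pisier and J. Roydor, Operator space theory from the maximal viewpoint, arXiv:2610.21929.

\bibitem{PS} T. Pytlik and R. Szwarc, An analytic family of uniformly bounded representations of free groups, Acta Math. 157 (1986).

\bibitem{RR} \'E. Ricard and J. Roydor, A noncommutative Amir-Cambern theorem for von Neumann algebras and nuclear $C^*$-algebras, J. Funct. Anal. 267 (2014), arXiv:1108.1970.

\end{thebibliography}

\end{document}
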